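\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\GI}{\textsc{GraphIsomorphism}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\col}{col}

\title{Tight Lasserre Gaps for Graph Isomorphism\\ on Bounded-Degree Graphs and Expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how far from isomorphic two connected graphs of degree at most $d$ can be if $\Omega(n)$ rounds of the Lasserre hierarchy do not distinguish them. Codenotti, Schoenebeck, and Snook found non-isomorphic expanders that survive this many rounds. O'Donnell, Wright, Wu, and Zhou found such pairs in which no bijection preserves a $1-10^{-14}$ fraction of the edges. We construct uncolored $d$-regular expanders that survive $\Omega_d(n)$ rounds although no bijection preserves more than a $20/\sqrt d$ fraction of the edges. Conversely, we show that surviving $O(n\log d/\log n)$ rounds forces some bijection to preserve a $1/(5\sqrt d)$ fraction. We also locate the point at which expansion begins to help. If the second eigenvalue is $o(d^{2/3})$, then surviving these rounds forces the graphs to agree on a $1-o(1)$ fraction of their edges. If it is allowed to be $5d^{2/3}$, the agreement can be $o(1)$.
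\end{abstract}

\section{Introduction}

We study the integrality gap of the Lasserre relaxations of \GI. For graphs $G$ and $H$ on $n$ vertices, let $\val(G,H)$ be the largest fraction of edges that a bijection between their vertex sets can preserve. We show that if the graphs are connected, have degree at most $d$, and pass a linear number of levels of the hierarchy, then the smallest possible value of $\val(G,H)$ is $\Theta(1/\sqrt d)$. In particular, for every $\varepsilon>0$ there are bounded-degree graphs with $\val(G,H)\le\varepsilon$ that $\Omega(n)$ levels fail to distinguish. The same statements hold for the Weisfeiler--Leman (WL) algorithm of linear dimension.

Although \GI\ can be solved in quasipolynomial time~\cite{Babai}, combinatorial and convex relaxations do badly on it. Cai, F\"urer, and Immerman~\cite{CFI} showed that WL needs dimension $\Omega(n)$. The WL hierarchy interleaves with the Sherali--Adams hierarchy~\cite{AM}, and matches the Lasserre hierarchy up to a constant factor in the level~\cite{AF,RS}. Codenotti, Schoenebeck, and Snook~\cite{CSS} proved that $\Omega(n)$ Lasserre levels fail even on cubic graphs of edge expansion $0.01$. Their two graphs differ in only two edges, so their result leaves open whether the relaxation is a good approximate test.

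The motivation of~\cite{CSS} was that semidefinite programs often do well on expanders~\cite{AKKSTV,BRS,GS}. Our results say how much expansion is needed for this to happen here. Our pairs of value $O(1/\sqrt d)$ have second eigenvalue $\lambda_2\le 2d^{3/4}$, and so have edge expansion $(\frac12-o(1))d$, which is asymptotically the largest possible. The exponent $3/4$ cannot be lowered for pairs of this value. For $\lambda_2$ between $d^{2/3}$ and $d^{3/4}$, the smallest value is $d/\lambda_2^2$ up to a factor $O(\log d)$, along the degrees that our construction supplies. Below $d^{2/3}$ the behavior changes, and any two graphs that pass $O(n\log d/\log n)$ levels are nearly isomorphic. Unlike in~\cite{CSS}, our degrees are large constants, and we do not compute the constant in $\Omega_d(n)$.

The lower bound encodes a linear system over $\F_q$ on a random lift of a small point--line configuration. The system is designed so that the edges of the first graph split into copies of one random graph. An arbitrary bijection, which need not respect any colors, then restricts to an embedding of that random graph, and a union bound controls all such embeddings. The upper bound individualizes $o(n)$ vertices and groups the resulting color classes into small clusters, using the irreducible representations of the associated matrix algebra.

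\paragraph{Related Results}
To our knowledge, the best previous gap at linear level is that of O'Donnell, Wright, Wu, and Zhou~\cite{OWWZ}, who obtain $\val(G,H)<1-10^{-14}$ for graphs with $O(n)$ edges. Recent work concerns dense graphs, where the relevant dimension is logarithmic. Dahan, Grohe, Neuen, and Novotn\'y~\cite{DGNN} show that dimension $O(\varepsilon^{-1}\log n)$ distinguishes graphs at edit distance $\varepsilon n^2$. Pikhurko and Verbitsky~\cite{PV} give graphs at edit distance $(\frac12-o(1))\binom n2$ that dimension $o(\log n)$ does not distinguish. These results do not address the sparse case.

Several of our tools come from earlier work. Our graphs are a variant of those of~\cite{CFI}, whose extension to group constraints appears in~\cite{BG}. The Lasserre vectors follow Grigoriev~\cite{Grigoriev} and Schoenebeck~\cite{Schoenebeck}, as extended to $\F_q$ by Tulsiani~\cite{Tulsiani} and applied to isomorphism in~\cite{CSS,OWWZ}. Randomness is used in place of colors in~\cite{OWWZ}, and a bijection is analyzed by averaging over transversals in~\cite[Lemma 9]{PV}. Our individualization step is an analogue of the conditioning in~\cite{BRS,GS}. The rounding uses the correlated sampling of Kleinberg and Tardos~\cite{KT}, together with random stars, which were used for quadratic assignment in~\cite{MMS}.

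\section{Background and Notation}

\paragraph{Graphs}
Graphs are simple and uncolored. We write $\lambda_2(G)$ for the second largest eigenvalue of the adjacency matrix. In a $d$-regular graph, every set $S$ with at most half of the vertices has at least $\frac12(d-\lambda_2)|S|$ outgoing edges.

A \emph{random $N$-lift} of a graph replaces each vertex by $N$ \emph{nodes}, and each edge by an independent, uniformly random perfect matching. The \emph{type} of a node is the vertex it came from.

\begin{theorem}[Bordenave and Collins~\cite{BC}]\label{thm:BC}
Fix $\varepsilon>0$ and a finite connected graph whose universal covering tree has spectral radius $\varrho$. With probability tending to $1$ as $N\to\infty$, the adjacency operator of a random $N$-lift has norm at most $\varrho+\varepsilon$ on the functions that sum to zero on each type.
\end{theorem}

For the $(q,k)$-biregular tree, $\varrho=\sqrt{q-1}+\sqrt{k-1}$.

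\paragraph{Isomorphisms and Permutations}
For $n$-vertex graphs $G$ and $H$, put
\[
\val(G,H)=\max_{\pi}\frac{|\{e\in E(G):\pi(e)\in E(H)\}|}{\max\{|E(G)|,|E(H)|\}},
\]
where $\pi$ ranges over all bijections $V(G)\to V(H)$. Let $\Sigma_r$ be the set of injective partial maps from $V(G)$ to $V(H)$ with at most $r$ vertices in the domain. The map defined only at $i$, with value $i'$, is written $i\to i'$. We let $\sigma\wedge\tau$ be the union of $\sigma$ and $\tau$ if that union is an injective partial map, and $\bot$ otherwise.

\paragraph{Colorings}
Let $S$ be a list of distinct vertices of $G$. The color $\col_0(x,y)$ records whether $x$ and $y$ are equal or adjacent, and their positions in $S$, if any. The color $\col_{t+1}(x,y)$ consists of $\col_t(x,y)$ and the multiset of pairs $(\col_t(x,z),\col_t(z,y))$ for $z\in V(G)$. We put $\col=\col_{n^2}$. This is the stable two-dimensional WL coloring with $S$ individualized. A \emph{cell} is a class of vertices under $x\mapsto\col(x,x)$. For cells $U,V$, let $I_U$ be the diagonal projection onto $U$, and let $J_{UV}$ be the indicator matrix of $U\times V$. The following facts are standard (see~\cite{CP}).
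\begin{itemize}
\item[(C1)] Each color class lies in $U\times V$ for some cells $U,V$, and is a biregular relation between them.
\item[(C2)] The complex span $\cA$ of the indicator matrices of the color classes is closed under products and adjoints. It contains the adjacency matrix and all $I_U$ and $J_{UV}$.
\item[(C3)] The color of a pair determines its distance. Enlarging $S$ refines the coloring. If $x\in S$, then $\col(x,y)$ is constant as $y$ ranges over a cell.
\end{itemize}

\paragraph{Fourier Analysis}
Throughout, $q$ is a prime and $\omega=\exp(2\pi\sqrt{-1}/q)$. A complex function on a finite vector space over $\F_q$ has a unique expansion $f(\xi)=\sum_\chi\hat f(\chi)\,\omega^{\chi(\xi)}$, where $\chi$ ranges over linear forms.

\paragraph{Probability}
An event holds \emph{with high probability} if its probability tends to $1$ as $N\to\infty$, with all other parameters fixed. A binomial variable with mean $\mu$ is at least $s\ge\mu$ with probability at most $(e\mu/s)^s$.

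\subsection{The Lasserre Relaxation of \GI}

Let $A$ and $B$ be the adjacency matrices of $G$ and $H$. An isomorphism is a permutation matrix $(x_{ii'})$ with $\sum_{i',j'}x_{ii'}x_{jj'}B_{i'j'}=A_{ij}$ for all $i,j$. We use the relaxation of this quadratic program from~\cite{CSS}. The pair $G,H$ is \emph{feasible at level $r$} if there are real vectors $\bv_\sigma$ for $\sigma\in\Sigma_r$ such that, with $\bv_\bot=0$,
\begin{subequations}\label{eq:L}
\begin{align}
&\|\bv_\emptyset\|=1,\label{eq:L1}\\
&\textstyle\sum_{i',j'}\langle \bv_{i\to i'},\bv_{j\to j'}\rangle B_{i'j'}=A_{ij}\quad\text{for all }i,j,\label{eq:L2}\\
&\langle \bv_\sigma,\bv_\tau\rangle\text{ depends only on }\sigma\wedge\tau,\text{ and is $0$ if }\sigma\wedge\tau=\bot,\label{eq:L3}\\
&\textstyle \bv_\sigma=\sum_{i'}\bv_{\sigma\wedge(i\to i')}\quad\text{for all }|\sigma|<r\text{ and }i\in V(G),\label{eq:L4}\\
&\textstyle \bv_\sigma=\sum_{i}\bv_{\sigma\wedge(i\to i')}\quad\text{for all }|\sigma|<r\text{ and }i'\in V(H).\label{eq:L5}
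\end{align}
\end{subequations}
Non-integer levels are rounded down. Given a solution, call $\sigma$ \emph{live} if $\bv_\sigma\ne0$.

\begin{lemma}\label{lem:live}
Let $r\ge2$. The empty map is live, restrictions of live maps are live, and live maps are partial isomorphisms. If $\sigma$ is live and $|\sigma|<r$, then there is a bijection $g:V(G)\to V(H)$ such that $\sigma\wedge(i\to g(i))$ is live for every $i$.
\end{lemma}

\begin{proof}
If $\tau\subseteq\sigma$, then $\langle \bv_\sigma,\bv_\tau\rangle=\|\bv_\sigma\|^2$, so restrictions of live maps are live. For fixed $i,j$, the numbers $\langle \bv_{i\to i'},\bv_{j\to j'}\rangle=\|\bv_{(i\to i')\wedge(j\to j')}\|^2$ are nonnegative and sum to $1$. By \eqref{eq:L2} they vanish whenever $B_{i'j'}\ne A_{ij}$. Hence live maps are partial isomorphisms. Finally, take inner products of \eqref{eq:L4} and \eqref{eq:L5} with $\bv_\sigma$. This shows that the matrix $\|\bv_{\sigma\wedge(i\to i')}\|^2/\|\bv_\sigma\|^2$ is doubly stochastic, so its support contains a perfect matching.
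\end{proof}

In other words, the live maps are a winning strategy in the bijective $r$-pebble game, which characterizes $(r-1)$-dimensional WL~\cite{CFI,Hella}. Thus our lower bound applies to WL. Our upper bound uses feasibility only through Lemma~\ref{lem:live}, so it applies to WL as well.

\subsection{The Graphs $X_b$}

\begin{definition}
A \emph{template} consists of \emph{points} in $\Omega=\F_q^{m+1}$, divided into parts $P_1,\dots,P_k$, and of sets of points called \emph{lines}. We use two kinds.
\begin{itemize}
\item[I.] Here $m=3$ and $k=2$. The parts are $P_1=\{(1,a,0,0):a\in\F_q\}$ and $P_2=\{(0,0,1,a):a\in\F_q\}$. The lines are all pairs with one point in each part.
\item[II.] Here $m=2$ and $2\le k\le q$. The parts are $P_t=\{(1,t,a):a\in\F_q\}$. The lines are the sets $\{(1,t,\alpha t+\alpha'):1\le t\le k\}$ for $\alpha,\alpha'\in\F_q$.
\end{itemize}
\end{definition}

\begin{claim}
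Both kinds of template have the following properties.
\begin{itemize}
\item[\rm(T1)] There are $q^2$ lines, each with one point in every part. Every point is on $q$ lines, and two points in different parts are on exactly one line.
\item[\rm(T2)] Any two points of a line form a basis of its span.
\item[\rm(T3)] Let $z\ne z'$ be on a line $L$, and let $L_1\ni z$ and $L_2\ni z'$ be lines other than $L$. Then $L_1\cup L\cup L_2$ spans $\Omega$.
\item[\rm(T4)] Let $w$ be a nonzero linear form on $\Omega$. The graph whose vertices are the points in $\ker w$, adjacent when they share a line, has spectral radius at most $\max\{k-1,\sqrt q\}$.
\end{itemize}
\end{claim}

\begin{proof}
(T1) and (T2) are immediate. In Template I, two points from $P_1$ and two from $P_2$ always span $\Omega$. This gives (T3), and shows that the graph in (T4) is edgeless or is a star with at most $q$ leaves. In Template II, distinct lines span distinct planes of $\F_q^3$, which gives (T3). If $\ker w$ contains two points of $P_t$, then it is the span of $P_t$, and the graph in (T4) is edgeless. Otherwise that graph has at most $k$ vertices.
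\end{proof}

Let $\Phi$ be a random $N$-lift of the point--line incidence graph of the template. Explicitly, for each incidence $z\in L$ choose a random permutation $\theta_{z,L}$ of $\{1,\dots,N\}$, and join the \emph{line node} $(L,a)$ to the \emph{point node} $(z,\theta_{z,L}(a))$. We write $u,v$ for point nodes and $\beta$ for line nodes. By (T1), two distinct point nodes have at most one common neighbor. Let $\Gamma$ be the graph on point nodes in which two are adjacent if they have a common neighbor in $\Phi$. It is an $N$-lift of the complete $k$-partite graph with parts of size $q$.

For a node $\nu$, let $Z_\nu\subseteq\Omega$ be the span of its type. Let $Q_\nu=\Omega/Z_\nu$, and let $W_\nu$ be the space of linear forms on $\Omega$ that vanish on $Z_\nu$. Thus $W_\nu$ is the dual of $Q_\nu$, and $|Q_v|=q^m$ and $|Q_\beta|=q^{m-1}$. If $v$ is adjacent to $\beta$, then $W_\beta\subseteq W_v$, and elements of $Q_v$ can be reduced to $Q_\beta$.

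\begin{definition}
Let $b$ assign an element $b_{v\beta}\in Q_\beta$ to each edge $v\beta$ of $\Phi$. The graph $X_b$ has a vertex $(v,x)$ for each point node $v$ and each $x\in Q_v$. Vertices $(u,x)$ and $(v,y)$ are adjacent if $u\neq v$ have a common neighbor $\beta$ and
\[
x-b_{u\beta}=y-b_{v\beta}\quad\text{in }Q_\beta .
\]
\end{definition}

Above an edge $uv$ of $\Gamma$, each vertex $(u,x)$ has $q$ neighbors. So $X_b$ has $n=kq^{m+1}N$ vertices and is regular of degree $d=q^2(k-1)$. We compare $X_0$ with $X_b$, where the $b_{v\beta}$ are independent and uniform.

\section{Lower Bounds for Graph Isomorphism}

We now state the main theorem and its converse.

\begin{theorem}\label{thm:main}
Fix a prime $q$ and a template. There is $\delta>0$ such that, with high probability, the $d$-regular $n$-vertex graphs $X_0$ and $X_b$ have the following properties.
\begin{itemize}
\item For Template I, where $d=q^2$, we have $\val(X_0,X_b)\le 20/\sqrt d$. For Template II, where $d=q^2(k-1)$, we have $\val(X_0,X_b)\le(22+4\ln q)/q$.
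\item The pair is feasible at level $\delta n$.
\item Both graphs have $\lambda_2\le 2d^{3/4}$ for Template I, and $\lambda_2\le3\sqrt{qd}$ for Template II.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:converse}
Let $d\ge2$, and let $G$ be a connected graph with $n\ge d^8$ vertices and maximum degree at most $d$. If $G,H$ is feasible at level $40n/\log_d n$, then
\[
\val(G,H)\ge\frac1{5\sqrt d}.
\]
If moreover $G$ is $d$-regular and $\lambda=1+\max\{\lambda_2(G),0\}$, then
\[
\val(G,H)\ge\frac{d}{8\lambda^2}\qquad\text{and}\qquad \val(G,H)\ge1-\frac{2\lambda^{3/2}}{d}.
\]
\end{theorem}

Fix a degree. A family of pairs of connected graphs is \emph{hard} if their order $n$ is unbounded and, for some $\delta>0$, every pair is feasible at level $\delta n$. Its \emph{value} is the limit superior of $\val$ as $n\to\infty$.

\begin{corollary}\label{cor:tight}
\begin{enumerate}
\item For every $d\ge2$, the infimum of the values of hard families of maximum degree at most $d$ lies between $1/(5\sqrt d)$ and $40/\sqrt d$.
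\item Hard $d$-regular families with $\lambda_2\le\varepsilon d^{2/3}$ have value at least $1-2(\varepsilon+d^{-2/3})^{3/2}$. For infinitely many $d$, there are hard $d$-regular families with $\lambda_2\le5d^{2/3}$ and value $O(d^{-1/3}\log d)$.
\item For each template with $q\ge 11$, every hard $d$-regular family that satisfies the eigenvalue bound of Theorem~\ref{thm:main} has value $\Omega(1/q)$. So the value in that theorem is optimal for its eigenvalue bound, up to a constant factor for Template I and a factor $O(\log q)$ for Template II.
\end{enumerate}
\end{corollary}

\begin{proof}
The lower bounds on the value follow from Theorem~\ref{thm:converse}, since $\delta n\ge40n/\log_dn$ for large $n$. For $q\ge11$, the graphs of Theorem~\ref{thm:main} have $\lambda_2<d$ and so are connected. The upper bound in part 1 is trivial for $d\le1600$. For larger $d$, use Template I with a prime $q\in(\sqrt d/2,\sqrt d\,]$. For part 2, use Template II with $k=q$, where $3\sqrt{qd}\le3q^2\le5d^{2/3}$.
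\end{proof}

Theorem~\ref{thm:main} rests on three lemmas.

\begin{lemma}\label{lem:far}
Put $h=6$ for Template I and $h=8+4\ln q$ for Template II. With high probability, $\val(X_0,X_b)\le(14+h)/q$.
\end{lemma}

\begin{lemma}\label{lem:feasible}
There is $\eta>0$, depending only on the template, such that with high probability over $\Phi$, the pair $X_0,X_b$ is feasible at level $\lfloor\eta N/96\rfloor$ for every $b$.
\end{lemma}

\begin{lemma}\label{lem:spectrum}
With high probability over $\Phi$, we have $\lambda_2(X_b)\le q\bigl(k-2+2\sqrt{q(k-1)}\bigr)$ for every $b$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first item is Lemma~\ref{lem:far}. The second is Lemma~\ref{lem:feasible}, with $\delta=\eta/(96kq^{m+1})$. For $k=2$, the bound in Lemma~\ref{lem:spectrum} is $2q^{3/2}=2d^{3/4}$. In general $k-2\le\sqrt{q(k-1)}$, so the bound is at most $3q\sqrt{q(k-1)}=3\sqrt{qd}$.
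\end{proof}

The remaining proofs are arranged as follows.
\begin{itemize}
\item Section~\ref{sec:far} proves Lemma~\ref{lem:far}.
\item Sections~\ref{sec:equations}--\ref{sec:vectors} attach a linear system to the pair, show that small combinations of its equations involve many variables, and define the vectors. Section~\ref{sec:verify} checks the constraints, which proves Lemma~\ref{lem:feasible}.
\item Section~\ref{sec:expander} proves Lemma~\ref{lem:spectrum}, and Section~\ref{sec:converse} proves Theorem~\ref{thm:converse}.
\end{itemize}

\subsection{$X_0$ and $X_b$ Are Far from Isomorphic}\label{sec:far}

For $t<t'$, let $\Gamma_{tt'}$ be the subgraph of $\Gamma$ induced by the nodes with types in $P_t\cup P_{t'}$. It has $2qN$ vertices and $q^2N$ edges, one for each line node. These graphs partition the edges of $\Gamma$. For $g\in\Omega$, define $\iota_g(v)=(v,g+Z_v)$.

\begin{claim}\label{cl:partition}
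The graphs $\iota_g(\Gamma_{tt'})$, for $g\in\Omega$ and $t<t'$, partition the edges of $X_0$.
\end{claim}

\begin{proof}
Let $uv$ be an edge of $\Gamma$, with common neighbor $\beta$. The edges of $X_0$ above it are the pairs $(x,y)\in Q_u\times Q_v$ that agree in $Q_\beta$, and there are $q^{m+1}=|\Omega|$ of them. The map $g\mapsto(g+Z_u,g+Z_v)$ takes values among these pairs. It is injective because $Z_u\cap Z_v=0$, so it is a bijection.
\end{proof}

\begin{claim}\label{cl:embed}
Fix $t<t'$. With high probability, every injection $\varphi:V(\Gamma_{tt'})\to V(X_b)$ sends at most $(14+h)qN$ edges to edges.
\end{claim}

\begin{proof}
Let $\bar\varphi(v)$ be the first coordinate of $\varphi(v)$. The map $\bar\varphi$ is at most $q^m$-to-one. Suppose that $\varphi$ preserves the edge $uv$ belonging to the line node $\beta$. Then $\bar\varphi(u)$ and $\bar\varphi(v)$ are distinct and have a unique common neighbor $\beta^*$. We count such edges in three cases.

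\medskip\noindent\emph{Case 1: $\beta^*\neq\beta$.} We show that with high probability, every $\varphi$ has fewer than $12qN$ such edges. Suppose some $\varphi$ has at least that many. For a uniformly random set $R$ of line nodes, each of these edges has $\beta\notin R$ and $\beta^*\in R$ with probability $1/4$. So there are disjoint sets $R,S$ of line nodes, with $|S|=s:=3qN$, such that
\begin{equation}\label{eq:predict}
\text{for the edge $uv$ of each $\beta\in S$, the nodes $\bar\varphi(u),\bar\varphi(v)$ have a common neighbor in $R$.}
\end{equation}
The node set of $\Phi$ is not random, and there are at most $(kqN)^{2qN}3^{q^2N}$ triples $(\bar\varphi,R,S)$. Fix one in which $\bar\varphi$ is at most $q^m$-to-one. Condition on all $\theta_{z,L}$ with $z\notin P_{t'}$, and on all edges of $\Phi$ at nodes of $R$.

For $\beta\in S$, the endpoint $u$ in part $t$ is now known. At most $qk$ nodes share a neighbor in $R$ with $\bar\varphi(u)$. So \eqref{eq:predict} confines the other endpoint $v$ to a known set of size at most $K:=kq^{m+1}$.

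Let $s_L$ be the number of nodes of type $L$ in $S$, and let $N_L\ge s_L$ be the number of nodes of type $L$ outside $R$. For $z\in L\cap P_{t'}$, the unexposed part of $\theta_{z,L}$ is a uniform bijection between two sets of size $N_L$. These bijections are independent. Hence \eqref{eq:predict} has probability at most
\[
\prod_L K^{s_L}\frac{(N_L-s_L)!}{N_L!}\le\frac{K^s}{\prod_L s_L!}\le\frac{(Kq^2)^s}{s!},
\]
where the last step bounds a multinomial coefficient by $(q^2)^s$. The sum over all triples is at most $e^{O(N)}N^{2qN-3qN}$, which tends to $0$.

\medskip\noindent\emph{Case 2: $\beta^*=\beta$, and $\bar\varphi$ moves an endpoint.} If $\bar\varphi(u)\ne u$, then $\beta$ is the unique common neighbor of $u$ and $\bar\varphi(u)$. So $u$ determines the edge, and there are at most $2qN$ such edges.

\medskip\noindent\emph{Case 3: $\bar\varphi$ fixes both endpoints.} Let $x_v$ be the second coordinate of $\varphi(v)$ if $\bar\varphi(v)=v$, and let $x_v=0$ otherwise. Every edge in this case satisfies $x_u-b_{u\beta}=x_v-b_{v\beta}$. Condition on $\Phi$. There are $q^{2mqN}$ labelings $(x_v)$, and a fixed labeling satisfies each of the $q^2N$ equations independently with probability $q^{1-m}$. The probability that some labeling satisfies at least $hqN$ of them is at most
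\[
q^{2mqN}\left(\frac{e\,q^{2-m}}{h}\right)^{hqN}.
\]
For $m=3$ and $h=6$, this equals $(e/6)^{6qN}$. For $m=2$ and $h=8+4\ln q$, it is at most $q^{4qN}e^{-hqN}=e^{-8qN}$. Both tend to $0$.

\medskip
Adding the three cases gives $(12+2+h)qN$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:far}]
With high probability, Claim~\ref{cl:embed} holds for all $t<t'$. Let $\pi:V(X_0)\to V(X_b)$ be any bijection. Applying the claim to $\pi\circ\iota_g$ shows that $\pi$ preserves at most a $(14+h)/q$ fraction of the edges in each piece of the partition in Claim~\ref{cl:partition}.
\end{proof}

\subsection{Relating Permutations to Linear Equations}\label{sec:equations}

For $\xi\in\prod_\nu Q_\nu$, define the bijection $T_\xi(v,x)=(v,x+\xi_v)$. It is an isomorphism from $X_0$ to $X_b$ if $\xi$ solves the system
\begin{equation}\label{eq:system}
\xi_v-\xi_\beta=b_{v\beta}\quad\text{in }Q_\beta,\qquad\text{for all }v\beta\in E(\Phi).
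\end{equation}
A linear form in $\xi$ is a tuple $\chi\in\bigoplus_\nu W_\nu$. Let $|\chi|$ be its number of nonzero entries.

A \emph{chain} $c$ assigns a form $c_{v\beta}\in W_\beta$ to each edge of $\Phi$. Let $|c|$ be the number of edges in its support. Applying these forms to \eqref{eq:system} and adding gives the equation $(\partial c)(\xi)=b(c)$, where
\[
(\partial c)_v=\sum_\beta c_{v\beta},\qquad(\partial c)_\beta=-\sum_vc_{v\beta},\qquad b(c)=\sum_{v\beta}c_{v\beta}(b_{v\beta}).
\]

\subsection{Small Combinations of Equations Involve Many Variables}

\begin{claim}\label{cl:sparse}
There is $\eta>0$ such that, with high probability, every set $F$ of at most $\eta N$ edges of $\Phi$ touches at least $\frac{23}{24}|F|$ nodes.
\end{claim}

\begin{proof}
Take $\eta\le1/2$. If the conclusion fails, then some $j\ge1$ nodes span at least $f=\lfloor24j/23\rfloor+1$ edges, where $f\le\eta N$. Note that $j/23\le f-j$ and $f\le3j$. Any $f$ specified edges are all present with probability at most $(2/N)^f$. If there are $M$ types, the expected number of such configurations is at most
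\[
\binom{MN}{j}\binom{j^2}{f}\Bigl(\frac2N\Bigr)^f\le\Bigl(\frac{eMN}{j}\Bigr)^j\Bigl(\frac{2ej}{N}\Bigr)^f\le\Bigl(8e^4M\,(j/N)^{1/23}\Bigr)^j .
\]
Choose $\eta$ so that $8e^4M\eta^{1/23}\le1/2$. For $j\le\eta N$, the $j$th term is at most $2^{-j}$, and it tends to $0$ for each fixed $j$. So the sum tends to $0$.
\end{proof}

Until the end of Section~\ref{sec:verify}, assume that $\Phi$ has this property and that $N$ is large.

\begin{proposition}\label{prop:boundary}
Every chain $c$ with $|c|\le\eta N$ satisfies $|\partial c|\ge|c|/24$.
\end{proposition}

\begin{proof}
Work in the subgraph of $\Phi$ formed by the support of $c$. A node $\nu$ of this subgraph with $(\partial c)_\nu=0$ has degree at least $2$. Call it \emph{quiet} if its degree is exactly $2$. Let $n_2$ be the number of quiet nodes, and let $n_3$ be the number of other nodes of the subgraph with $(\partial c)_\nu=0$.

The two forms at a quiet node are negatives of each other. Suppose that $u,\beta,v$ is a path of quiet nodes. Let $\beta_1$ and $\beta_2$ be the other neighbors of $u$ and $v$. Then the nonzero form $c_{u\beta}$ lies in $W_{\beta_1}\cap W_\beta\cap W_{\beta_2}$. The neighbors of a node of $\Phi$ have distinct types, so this contradicts (T3).

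Every path or cycle on at least four nodes contains a point node, a line node, and a point node in succession. Hence the quiet nodes induce disjoint paths, each with at most three nodes. A path with $j\le3$ nodes meets $j+1\ge4j/3$ edges of the support, and different paths meet different edges. Therefore $n_2\le\frac34|c|$. Counting degrees gives $2n_2+3n_3\le2|c|$, and so
\[
n_2+n_3\le\frac{2|c|+n_2}{3}\le\frac{11}{12}|c|.
\]
The support touches at least $\frac{23}{24}|c|$ nodes, so $\partial c$ is nonzero on at least $|c|/24$ of them.
\end{proof}

Put $r=\lfloor\eta N/96\rfloor$. Call a form $\chi$ with $|\chi|\le2r$ \emph{derivable} if $\chi=\partial c$ for some chain with $|c|\le\eta N$.

\begin{corollary}\label{cor:derivable}
A derivable form $\chi$ has only one such chain, which we denote by $c(\chi)$. If $\chi,\chi'$ are derivable and $|\chi\pm\chi'|\le2r$, then $\chi\pm\chi'$ is derivable, and $c(\chi\pm\chi')=c(\chi)\pm c(\chi')$.
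\end{corollary}

\begin{proof}
By Proposition~\ref{prop:boundary}, any such chain has size at most $48r\le\eta N/2$. So the sum or difference of two of them has size at most $\eta N$. This gives the second statement. It also gives the first, because a chain of size at most $\eta N$ with $\partial c=0$ is zero.
\end{proof}

\subsection{The Vectors}\label{sec:vectors}

Define a linear functional $\pE$ on the span of the functions $\omega^{\chi(\xi)}$ with $|\chi|\le2r$ by
\[
\pE\bigl[\omega^{\chi(\xi)}\bigr]=\begin{cases}\omega^{b(c(\chi))}&\text{if $\chi$ is derivable,}\\0&\text{otherwise.}\end{cases}
\]
Call two forms of size at most $r$ equivalent if their difference is derivable. By Corollary~\ref{cor:derivable}, this is an equivalence relation. Choose a representative $\chi_0$ of each class $[\chi]$, and orthonormal complex vectors $\be_{[\chi]}$ indexed by the classes. Put $\be_\chi=\omega^{b(c(\chi-\chi_0))}\be_{[\chi]}$. The same corollary gives
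\begin{equation}\label{eq:gram}
\langle\be_\chi,\be_{\chi'}\rangle=\pE\bigl[\omega^{(\chi-\chi')(\xi)}\bigr].
\end{equation}

\begin{definition}
For an injective partial map $\sigma$, let $h_\sigma(\xi)$ be $1$ if $T_\xi$ extends $\sigma$, and $0$ otherwise. Put $h_\bot=0$. For $\sigma\in\Sigma_r$, define
\[
\bv_\sigma=\sum_{|\chi|\le r}\hat h_\sigma(\chi)\,\be_\chi .
\]
\end{definition}

The function $h_\sigma$ depends on at most $|\sigma|$ entries of $\xi$. So this sum includes all of its nonzero Fourier coefficients.

\section{Verifying the Lasserre Constraints}\label{sec:verify}

\begin{proof}[Proof of Lemma~\ref{lem:feasible}]
Each $T_\xi$ is a bijection, so $h_\sigma h_\tau=h_{\sigma\wedge\tau}$. Since $h_\tau$ is real, \eqref{eq:gram} gives
\[
\langle\bv_\sigma,\bv_\tau\rangle=\pE\bigl[h_\sigma\overline{h_\tau}\bigr]=\pE[h_{\sigma\wedge\tau}].
\]
This proves \eqref{eq:L1} and \eqref{eq:L3}. These Hermitian inner products are symmetric in $\sigma$ and $\tau$, so they are real. We may therefore regard the vectors as real by separating real and imaginary parts.

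We also have $\sum_{i'}h_{i\to i'}=1$ and $\sum_ih_{i\to i'}=1$. Multiplying by $h_\sigma$ and using the linearity of the map $h_\sigma\mapsto\bv_\sigma$ gives \eqref{eq:L4} and \eqref{eq:L5}.

It remains to check \eqref{eq:L2}. Let $i=(u,x)$ and $j=(v,y)$. The left side of \eqref{eq:L2} is $\pE[B_{T_\xi i,T_\xi j}]$. If $uv$ is not an edge of $\Gamma$, then both sides are $0$. Otherwise let $\beta$ be the common neighbor of $u$ and $v$. Then
\[
B_{T_\xi i,T_\xi j}=\frac1{|W_\beta|}\sum_{w\in W_\beta}\omega^{w(x-y)}\,\omega^{-w(b_{u\beta}-b_{v\beta})}\,\omega^{w(\xi_u-\xi_v)}.
\]
The form $w(\xi_u-\xi_v)$ is derived by the chain with $c_{u\beta}=w$ and $c_{v\beta}=-w$. So $\pE$ replaces the last factor by $\omega^{w(b_{u\beta}-b_{v\beta})}$. What remains is the average of $\omega^{w(x-y)}$ over $w\in W_\beta$. It is $1$ if $x=y$ in $Q_\beta$ and $0$ otherwise, and so equals $A_{ij}$.
\end{proof}

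\section{$X_b$ Is an Expander}\label{sec:expander}

\begin{proof}[Proof of Lemma~\ref{lem:spectrum}]
Put $\kappa=k-2+2\sqrt{q(k-1)}$. We first bound $\lambda_2(\Gamma)$. Let $D$ be the incidence matrix of $\Phi$, with rows indexed by point nodes and columns by line nodes. The adjacency matrix of $\Gamma$ is $DD^\top-qI$. On functions that are constant on each type, it acts as the complete $k$-partite graph, whose eigenvalues other than the top one are $0$ and $-q$. On the orthogonal complement, Theorem~\ref{thm:BC} bounds its eigenvalues with high probability by
\[
\bigl(\sqrt{q-1}+\sqrt{k-1}+\varepsilon\bigr)^2-q,
\]
which is less than $\kappa$ for small $\varepsilon$. So $\lambda_2(\Gamma)\le\kappa$.

Now let $B$ be the adjacency matrix of $X_b$. For a point node $v$ and $w\in W_v$, let $\psi_{v,w}$ take the value $\omega^{w(y)}$ at $(v,y)$, and vanish above all other nodes. These functions form an orthogonal basis, and all have the same norm.

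Let $u\neq v$ have common neighbor $\beta$. The neighbors of $(u,x)$ above $v$ form a coset of $Z_\beta/Z_v$. The sum of $\omega^{w(y)}$ over this coset is zero unless $w\in W_\beta$. By (T2), this last condition is equivalent to $w\in W_u$. Hence
\[
B\psi_{v,w}=q\sum_{u:\ uv\in E(\Gamma),\ w\in W_u}\omega^{w(b_{v\beta}-b_{u\beta})}\,\psi_{u,w},
\]
where $\beta$ depends on $u$. So $B$ is block diagonal, with one block for each linear form $w$ on $\Omega$.

The block for $w=0$ is $q$ times the adjacency matrix of $\Gamma$. For $w\ne0$, the absolute values of the entries of the block form $q$ times the adjacency matrix of a lift of the graph in (T4). A finite lift has the same spectral radius as its base. So this block has norm at most $q\max\{k-1,\sqrt q\}\le q\kappa$. Therefore $\lambda_2(X_b)\le q\kappa$.
\end{proof}

\section{The Matching Upper Bound}\label{sec:converse}

In this section we prove Theorem~\ref{thm:converse}. Let $G$ and $H$ be as in its statement, let $A$ be the adjacency matrix of $G$, and put
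\[
r=\lfloor40n/\log_dn\rfloor,\qquad R=\lfloor\tfrac18\log_dn\rfloor\ge1,\qquad \Lambda=\lfloor 2n^{3/8}\rfloor.
\]
We have $R\ge\frac1{16}\log_dn$, and $d$, $R$, and $d^R$ are all at most $n^{1/8}$. Together with $\log_dn\le4n^{5/8}$, this gives
\begin{equation}\label{eq:parameters}
2n/R+\Lambda\le 40n/\log_dn,\qquad\max\{R,d+1\}\,d^{2R}\le\Lambda,\qquad d\Lambda\le n,\qquad \Lambda\ge3.
\end{equation}
Call cells $U,V$, possibly equal, \emph{linked} if $U\times V$ is not a single color class.

\begin{claim}\label{cl:individualize}
There is a list $S$ of at most $2n/R$ vertices of $G$ for which every cell has at most $d^{2R}$ vertices and is linked to fewer than $R$ cells.
\end{claim}

\begin{proof}
Start with a maximal set of vertices at pairwise distance more than $2R$. The balls of radius $R$ around them are disjoint. Each has at least $R$ vertices, because $G$ is connected. So the set has at most $n/R$ members. Every vertex is within distance $2R$ of a member. By (C3), each cell lies in a sphere of radius at most $2R$, and so has at most $d^{2R}$ vertices.

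While some cell $U$ is linked to at least $R$ cells, add a vertex $x\in U$ to $S$. If $V$ is linked to $U$, then by (C1) the pairs in $\{x\}\times V$ have at least two colors. So $V$ splits, by (C3). Each step increases the number of cells by at least $R$, and hence there are at most $n/R$ steps.
\end{proof}

Fix this $S$, and note that $|S|+\Lambda\le r$. By Lemma~\ref{lem:live}, there is a live map $\sigma$ with domain $S$. Color $H$ using the list $\sigma(S)$. For a cell $U$ of $G$, let $U'$ be the set of vertices of $H$ with the same diagonal color.

\begin{claim}\label{cl:local}
The sets $U'$ partition $V(H)$, and $|U'|=|U|$. If $C$ is a union of cells and $|C|\le\Lambda$, then there is an isomorphism from $G[C]$ to an induced subgraph of $H$ that maps each cell $U\subseteq C$ onto $U'$.
\end{claim}

\begin{proof}
We show by induction on $t$ that every live $\tau\supseteq\sigma$ preserves $\col_t$ on pairs in its domain. This holds for $t=0$, since $\tau$ is a partial isomorphism extending $\sigma$. For the inductive step, let $x,y$ be in the domain of $\tau$, and restrict $\tau$ to $S\cup\{x,y\}$. Lemma~\ref{lem:live} gives a bijection $g$ such that adding any one pair $z\to g(z)$ keeps the map live. By induction, $g$ matches the multisets that define $\col_{t+1}(x,y)$ and $\col_{t+1}(\tau(x),\tau(y))$. This completes the induction.

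The bijection that Lemma~\ref{lem:live} gives for $\sigma$ itself maps each $U$ into $U'$. This proves the first statement. For the second, extend $\sigma$ one vertex at a time to a live map defined on $S\cup C$.
\end{proof}

Taking $C=U\cup V$ shows that corresponding pairs of cells span equally many edges. In particular, $|E(G)|=|E(H)|$.

A \emph{clustering} is a partition of $V(G)$ into unions of cells, each with at most $\Lambda$ vertices. Combining the isomorphisms of Claim~\ref{cl:local} gives a bijection that preserves every edge inside a cluster. So $\val(G,H)$ is at least the fraction of edges inside the clusters of any clustering.

Let $a(U,V)$ be the number of neighbors in $V$ of a vertex in $U$. For an edge of $G$ with ends in $U$ and $V$, define its \emph{density} and \emph{multiplicity} by
\[
p=\frac{a(U,V)}{|V|}=\frac{a(V,U)}{|U|},\qquad\mu=\max\{a(U,V),a(V,U)\}=p\max\{|U|,|V|\}.
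\]
Below, $\E$ denotes the average over the edges of $G$. We give three roundings, suited to edges of high density, high multiplicity, and low multiplicity.

\begin{lemma}\label{lem:dense}
$\val(G,H)\ge\E[p]$.
\end{lemma}

\begin{proof}
Map each cell $U$ onto $U'$ by an independent uniform bijection. An edge between distinct cells is preserved with probability $p$. An edge inside $U$ is preserved with probability $a(U,U)/(|U|-1)\ge p$.
\end{proof}

\begin{lemma}\label{lem:stars}
Some clustering contains at least an $\E[\mu/(4d)]$ fraction of the edges.
\end{lemma}

\begin{proof}
Make each cell a center independently with probability $1/2$. Each other cell $U$ picks at most one cell, choosing $V$ with probability $a(U,V)/d$. It joins $V$ if $V$ is a center, and otherwise stays alone. If $U$ joins $V$, then every vertex of $U$ has a neighbor in $V$. So each cluster has at most $(d+1)d^{2R}\le\Lambda$ vertices. Distinct cells $U,V$ are in the same cluster with probability at least $\max\{a(U,V),a(V,U)\}/(4d)$. Edges inside a cell are always inside a cluster.
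\end{proof}

\begin{lemma}\label{lem:representations}
Some clustering contains at least an $\E[(1-p)/(2\mu)]$ fraction of the edges.
\end{lemma}

\begin{proof}
The algebra $\cA$ of (C2) is closed under adjoints, so it is a direct sum of full matrix algebras. Let $\Pi_0,\dots,\Pi_s$ be the identity elements of the summands. They are orthogonal projections that commute with $\cA$ and sum to the identity. By (C1), the matrices $J_{UV}$ span a two-sided ideal of $\cA$, and this ideal is a full matrix algebra. We number the summands so that it is summand $0$. Thus $\Pi_0=\sum_UJ_{UU}/|U|$.

For each cell $U$, define
\[
w_\rho(U)=\rank(\Pi_\rho I_U).
\]
Then $\sum_\rho w_\rho(U)=|U|$ and $w_0(U)=1$. We need two properties of these weights.

First, suppose that $\rho\ne0$ and that $w_\rho(U)$ and $w_\rho(V)$ are positive. Then $\Pi_\rho I_U$ and $\Pi_\rho I_V$ are nonzero elements of the full matrix algebra $\Pi_\rho\cA$. So $I_UYI_V\ne0$ for some $Y\in\Pi_\rho\cA$. This matrix is annihilated by $\Pi_0$, and is therefore not a multiple of $J_{UV}$. Hence $U$ and $V$ are linked. By Claim~\ref{cl:individualize}, for each $\rho\ne0$ there are fewer than $R$ cells with $w_\rho(U)>0$.

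Second, let $U,V$ be cells joined by an edge, and put $A_{UV}=I_UAI_V$. Its squared Frobenius norm is $a(U,V)|U|$. Its squared operator norm is $a(U,V)a(V,U)$, by biregularity. So its rank is at least the ratio of these, which is $1/p$. On the other hand, $A_{UV}=\sum_\rho(\Pi_\rho I_U)A(\Pi_\rho I_V)$, and the term with index $\rho$ has rank at most $\min\{w_\rho(U),w_\rho(V)\}$. Subtracting the term $\rho=0$ gives
\begin{equation}\label{eq:overlap}
\sum_{\rho\ne0}\min\left\{\frac{w_\rho(U)}{|U|},\frac{w_\rho(V)}{|V|}\right\}\ge\frac{1/p-1}{\max\{|U|,|V|\}}=\frac{1-p}{\mu}.
\end{equation}

Now draw independent uniform samples $(\rho_j,y_j)\in\{0,\dots,s\}\times[0,1]$ for $j=1,2,\dots$. Each cell $U$ selects the first $j$ with $y_j<w_{\rho_j}(U)/|U|$. Cells that select the same $j$ form a cluster if $\rho_j\ne0$, and each stays alone if $\rho_j=0$. By the first property, every cluster has at most $Rd^{2R}\le\Lambda$ vertices.

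For distinct cells $U,V$ joined by an edge, consider the first sample selected by either of them. The probability that both select it and that $\rho_j\ne0$ is
\[
\frac{\sum_{\rho\ne0}\min\{w_\rho(U)/|U|,\ w_\rho(V)/|V|\}}{\sum_\rho\max\{w_\rho(U)/|U|,\ w_\rho(V)/|V|\}}.
\]
The denominator is at most $2$. By \eqref{eq:overlap}, the probability is at least $(1-p)/(2\mu)$. Edges inside a cell are again always inside a cluster.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
Since $\mu\ge1$, we have $p+(1-p)/(2\mu)\ge1/(2\mu)$. Lemmas~\ref{lem:dense} and~\ref{lem:representations} therefore give
\begin{equation}\label{eq:two}
2\val(G,H)\ge\E\Bigl[\frac1{2\mu}\Bigr].
\end{equation}
Adding Lemma~\ref{lem:stars} and applying the inequality of arithmetic and geometric means gives
\[
3\val(G,H)\ge\E\Bigl[\frac1{2\mu}+\frac{\mu}{4d}\Bigr]\ge\frac1{\sqrt{2d}}.
\]
As $3\sqrt2<5$, this proves the first assertion.

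Now let $G$ be $d$-regular. Every real vector $f$ supported on at most $\Lambda$ vertices satisfies
\begin{equation}\label{eq:small}
f^\top Af\le\max\{\lambda_2,0\}\|f\|^2+\frac dn\Bigl(\sum_xf(x)\Bigr)^2\le\lambda\|f\|^2,
\end{equation}
by Cauchy--Schwarz and \eqref{eq:parameters}. Applied to the indicator vectors of clusters, this shows that any clustering contains at most a $\lambda/d$ fraction of the edges. So Lemma~\ref{lem:representations} gives
\begin{equation}\label{eq:first}
\E\Bigl[\frac{1-p}{\mu}\Bigr]\le\frac{2\lambda}{d}.
\end{equation}

Next we bound the average multiplicity. Fix a cell $U$, and put $f=\mathbf 1_U/\sqrt{|U|}$, $\gamma=\|Af\|$, and $g=Af/\gamma$. The vector $Ag$ is nonnegative and constant on cells, and $\langle Ag,f\rangle=\gamma$. So $Ag\ge\gamma f$ entrywise, and hence $A(f+g)\ge\gamma(f+g)$. The vector $f+g$ is nonnegative and is supported on at most $(d+1)|U|\le\Lambda$ vertices. By \eqref{eq:small}, $\gamma\le\lambda$. In other words,
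\[
\sum_Va(U,V)\,a(V,U)=\gamma^2\le\lambda^2 .
\]
Thus the average of $a(V,U)$ over the directed edges leaving a vertex of $U$ is at most $\lambda^2/d$, where $V$ is the cell of the other end. Since $\mu\le a(U,V)+a(V,U)$, we obtain
\begin{equation}\label{eq:second}
\E[\mu]\le\frac{2\lambda^2}{d}.
\end{equation}

By \eqref{eq:two}, \eqref{eq:second}, and convexity, $\val(G,H)\ge1/(4\E[\mu])\ge d/(8\lambda^2)$. Finally, Lemma~\ref{lem:dense}, Cauchy--Schwarz, \eqref{eq:first}, and \eqref{eq:second} give
\[
1-\val(G,H)\le\E[1-p]\le\E\bigl[\sqrt{1-p}\,\bigr]\le\sqrt{\E\Bigl[\frac{1-p}{\mu}\Bigr]\,\E[\mu]}\le\frac{2\lambda^{3/2}}{d}.\qedhere
\]
\end{proof}

\end{document}
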